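\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\swapnumbers
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\def\E{\mathcal{E}}\def\F{\mathcal{F}}\def\G{\mathcal{G}}
\def\L{\mathcal{L}}\def\N{\mathcal{N}}\def\Z{\mathcal{Z}}
\def\ZZ{\mathbb{Z}}\def\QQ{\mathbb{Q}}\def\FF{\mathbb{F}}
\def\ft{\mathfrak{t}}\def\fm{\mathfrak{m}}
\def\sS{\mathsf{S}}\def\sT{\mathsf{T}}\def\sA{\mathsf{A}}\def\sM{\mathsf{M}}
\def\Aut{\operatorname{Aut}}\def\Out{\operatorname{Out}}\def\Inn{\operatorname{Inn}}
\def\Hom{\operatorname{Hom}}\def\End{\operatorname{End}}\def\Ad{\operatorname{Ad}}
\def\SL{\operatorname{SL}}\def\Sym{\operatorname{Sym}}
\def\typ{\mathrm{typ}}\def\geom{\mathrm{geom}}\def\fus{\mathrm{fus}}
\newcommand{\gen}[1]{\langle #1\rangle}
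\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} (\emph{#2}).}

\title[Torus normalisers and unstable Adams operations]{Maximal torus normalisers and unstable Adams operations on $p$-local compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Connected compact Lie groups and $p$-compact groups, together with their automorphisms, are controlled by the normaliser of a maximal torus. We define roots for an arbitrary $p$-local compact group, and prove that its fusion system is determined by the torus normaliser and the roots. We also prove that self equivalences are detected on the normaliser. As a consequence we compute the group of unstable Adams operations of every weakly connected $p$-local compact group, at every prime, as an extension of its group of degrees by a first cohomology group. In the connected case there is, up to inner operations, exactly one operation of each degree, and self equivalences are determined by rational cohomology.
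\end{abstract}

\maketitle

\section{Introduction}

Jackowski, McClure and Oliver \cite{JMO} proved that an unstable Adams operation on the classifying space of a connected compact Lie group is determined up to homotopy by its degree. For connected $p$-compact groups the same follows from the classification \cite{AGMV,AG2}. There it is one case of a principle known as $N$-determinism \cite{Mo}: the group and its self equivalences can be read off from the normaliser of a maximal torus, provided that at the prime $2$ one keeps track of the root subgroups \cite{AG1}. Our purpose is to establish this principle for $p$-local compact groups, and to use it to compute their groups of unstable Adams operations.

Let $\G=(S,\F,\L)$ be a $p$-local compact group with maximal torus $T$ and Weyl group $W=\Aut_\F(T)$. It is \emph{weakly connected} if $C_S(T)=T$. In that case $N=\Aut_\L(T)$ is an extension of $W$ by $T$ with Sylow $p$-subgroup $S$. We call $\G$ \emph{connected} if every element of $S$ is $\F$-conjugate into $T$; this implies weak connectivity. A \emph{normal Adams automorphism} of degree $\zeta\in\ZZ_p^\times$ is an automorphism of $S$ which is the $\zeta$-power map on $T$ and the identity on $S/T$. The automorphisms of $\L$ which cover these form the group $\Ad(\G)$ of \emph{unstable Adams operations} of Junod, Levi and Libman \cite{JLL}. Its image in $\Out(B\G)$ is $\Ad^\geom(\G)$, and $\Inn_T(\G)$ is the subgroup of conjugations by elements of $T$. We write $\Gamma_n(p)$ for the group of $p$-adic units congruent to $1$ modulo $p^n$.

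The closest earlier work is that of Levi and Libman \cite{LL2}. For weakly connected $\G$, their Theorem 1.2 gives an exact sequence
\[
1\to D(\F)\to\Ad(\G)/\Inn_T(\G)\to\Ad^\geom(\G)\to1,
\]
where $D(\F)$ is the group of degrees of the Adams automorphisms in $\Aut_\F(S)$. Assuming $H^1(W,T)=0$, they identify the kernel of the degree map on the middle group with $\varprojlim^1\Z$, where $\Z$ is the centre functor on the centric orbit category \cite[Proposition 1.3]{LL2}. They also bound its image from above and below. This leaves the middle group undetermined, and leaves uniqueness open at $p=2$ even when $H^1(W,T)=0$.

A \emph{root} of $\F$ will be a pair $(K,C)$ of commuting subgroups of $S$ with $T\le KC$. Roughly, $K$ is a Sylow subgroup of a copy of $\mathrm{SU}(p)$ or $\mathrm{PU}(p)$ which is centralised by $C$; see Definition \ref{root}. Let $\N$ be the full subcategory of $\L$ whose objects contain $T$.

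\begin{thm}\label{A}
Let $\G=(S,\F,\L)$ be any $p$-local compact group.
\begin{enumerate}[\rm(i)]
\item If $\F'$ is a saturated fusion system over $S$ with $N_{\F'}(T)=N_\F(T)$ and with the same roots as $\F$, then $\F'=\F$. Hence an automorphism of $S$ preserves $\F$ if and only if it preserves $N_\F(T)$ and permutes the roots.
\item The restriction map $\Out(B\G)\cong\Out_\typ(\L)\to\Out_\typ(\N)$ is injective.
\item If $\G$ is weakly connected, then $\varprojlim^1\Z=0$. Moreover, $\Out(B\G)$ is isomorphic to the subgroup of $\Out(N)$ represented by the automorphisms which normalise $S$ and permute the roots.
\end{enumerate}
\end{thm}

At odd primes, Adams automorphisms respect the roots automatically.

\begin{prop}\label{B}
Let $p$ be odd and let $\G$ be any $p$-local compact group. A normal Adams automorphism of $S$ preserves $\F$ if and only if it preserves $N_\F(T)$.
\end{prop}

At the prime $2$ the roots do matter. Let $W_0$ be the normal closure in $W$ of the groups $\Aut_K(T)$, and let $Z$ be the intersection of the $W$-conjugates of the groups $T\cap C$, where $(K,C)$ runs over all roots. (If there are none, $Z=T$.) Set $\pi=W/W_0$. For $p=2$ these play the parts of the group of components and the centre of the identity component.

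\begin{thm}\label{C}
Let $\G$ be a weakly connected $p$-local compact group.
\begin{enumerate}[\rm(i)]
\item If $p$ is odd, there is an exact sequence
\[
1\to H^1(W,T)\to\Ad(\G)/\Inn_T(\G)\xrightarrow{\ \deg\ }\Gamma_n(p)\to1,
\]
where $p^n$ is the order of the extension class of $S$ in $H^2(S/T,T)$.
\item If $p=2$, there is an exact sequence
\[
1\to H^1(\pi,Z)\to\Ad(\G)/\Inn_T(\G)\xrightarrow{\ \deg\ }\Gamma_{n+1}(2)\to1,
\]
where $2^n$ is the order of the class $\kappa\in H^2(\pi,Z)$ defined in \eqref{kappa}.
\end{enumerate}
\end{thm}

So the hypothesis $H^1(W,T)=0$ of \cite{LL2} is necessary as well as sufficient for uniqueness when $p$ is odd. When $p=2$ it is sufficient but not necessary. For instance, $\mathrm{SO}(3)\times\mathrm O(2)$ has $H^1(W,T)\cong(\ZZ/2)^2$ and $H^1(\pi,Z)=0$. For connected groups no hypothesis is needed.

\begin{thm}\label{D}
Let $\G$ be a connected $p$-local compact group. Then the degree induces isomorphisms
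\[
\Ad(\G)/\Inn_T(\G)\cong\ZZ_p^\times\qquad\text{and}\qquad\Ad^\geom(\G)\cong\ZZ_p^\times/D(\F).
\]
Two self equivalences of $B\G$ are homotopic if and only if they induce the same map on $H^*(B\G;\ZZ_p)\otimes\QQ$.
\end{thm}

Connected $p$-local compact groups need not come from $p$-compact groups, and their Weyl groups need not be generated by pseudo-reflections \cite{GLR,OR}. We use no classification of $p$-compact groups or of fusion systems. The classification of finite reflection groups enters only in Theorems \ref{C}(ii) and \ref{D}. One point is left open. If $p=2$ and $\G$ is not weakly connected, we determine the image of the map in Theorem \ref{A}(ii) only modulo automorphisms of $\N$ which are the identity on $S$.

Our roots are modelled on the root subgroups of Tits \cite{Ti}, Dwyer--Wilkerson \cite{DW} and Andersen--Grodal \cite{AG1}. The local configurations of Section \ref{sec:roots} were known in rank one \cite{Go} and when $S$ has an abelian subgroup of index $p$ \cite{OR}. The choice of a minimal subgroup generated by two conjugates of a quadratically acting group, with which that section starts, is a standard device of the amalgam method.

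Section \ref{sec:rec} gathers background. In Section \ref{sec:roots} we define roots and describe the essential subgroups which do not contain $T$. Section \ref{sec:fus} contains the proofs of Theorem \ref{A}(i) and Proposition \ref{B}, and Section \ref{sec:self} completes the proof of Theorem \ref{A}. Theorems \ref{C} and \ref{D} are proved in Sections \ref{sec:ad} and \ref{sec:conn}.

\section{Recollections on fusion and linking systems}\label{sec:rec}

We follow the terminology of \cite{BLO1}. The identity component of a discrete $p$-toral group $P$ is $P_0$, and its order is the pair $(\operatorname{rk}P_0,|P/P_0|)$. We write $c_g$ for conjugation by $g$. For an automorphism $\sigma$ of $P$ we write $P^\sigma$ for its fixed subgroup and $[P,\sigma]=\gen{x^{-1}\sigma(x):x\in P}$. For a saturated fusion system $\F$ over $S$ we shall use the following facts.

\begin{enumerate}[(F1)]
\item If $P'$ is a fully normalised conjugate of $P$, then some $\chi\in\Hom_\F(N_S(P),S)$ maps $P$ onto $P'$, and $N_\F(P')$ is saturated \cite[Lemma 1.7, Theorem 2.3]{BLO2}.
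\item Every morphism is a composite of restrictions of automorphisms of fully normalised centric radical subgroups, and these lie in finitely many conjugacy classes \cite[Section 3]{BLO1}.
\item If $Q\le P$ is centric, then two $\F$-morphisms on $P$ which agree on $Q$ differ by $c_y$ for some $y\in Z(Q)$ \cite[Proposition 2.8]{BLO1}.
\item The group $\Out_\F(P)$ is finite, so $\Aut_\F(P)$ is locally finite. Hence the usual results on coprime action apply, and an $\F$-automorphism which is trivial on the factors of a finite subnormal series is a $p$-element. If $P<R\le S$, then $P<N_R(P)$ \cite[Sections 1, 2]{BLO1}.
\item There is an isomorphism $\Out(B\G)\cong\Out_\typ(\L)$ and an exact sequence
\[
1\to\varprojlim\nolimits^1\Z\to\Out_\typ(\L)\to\Out_\fus(S)\to1,
\]
in which the first term vanishes for odd $p$ \cite[Section 7]{BLO1}, \cite{LL1}.
\end{enumerate}

Here $\Out_\fus(S)$ is the group of fusion preserving automorphisms modulo $\Aut_\F(S)$. The group $\Out_\typ(\L)$ consists of the isotypical automorphisms which preserve inclusions, modulo conjugations by $\Aut_\L(S)$, and $\Out_\typ(\N)$ is defined in the same way. Morphisms of $\L$ have unique restrictions to centric subgroups and are determined by them \cite[Section 1]{JLL}.

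Every morphism defined on $T$ maps $T$ onto itself. So (F1) implies:
\begin{enumerate}
\item[(F6)] A subgroup which is conjugate into $T$ lies in $T$ if it is fully normalised, or if it centralises $T$.
\end{enumerate}

All our inductions on fusion systems go through the next lemma.

\begin{lem}\label{ind}
Let $\F_1\subsetneq\F$ be a fusion subsystem over $S$, not necessarily saturated. Then there is a fully normalised $\F$-centric subgroup $E$ with the following properties, where $G=\Aut_\F(E)$ and $H=\Aut_{\F_1}(E)$.
\begin{enumerate}[\rm(a)]
\item Every $\F$-morphism whose source has larger order than $E$ lies in $\F_1$.
\item $H\ne G$, and for $g\in G\setminus H$ every $p$-element of $H\cap{}^gH$ is inner.
\end{enumerate}
\end{lem}

\begin{proof}
By (F2) we can choose a fully normalised centric radical $E$ of largest order with $H\neq G$, and then (a) holds. Suppose that $H\cap{}^gH$ contains a non-inner $p$-element. Since $\Aut_S(E)$ is a Sylow $p$-subgroup of $H$, some $\varphi\in HgH$ conjugates a non-inner element of $\Aut_S(E)$ into $\Aut_S(E)$. By the extension axiom $\varphi$ extends to a larger subgroup. So $\varphi\in H$ by (a), and $g\in H$.
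\end{proof}

\begin{lem}\label{ext}
Let $Q\trianglelefteq P\le S$ with $Q$ centric. Let $\alpha\in\Aut(P)$ have order $p+1$, and suppose that $Y=[P,\alpha]\le Q$ and $\alpha|_Q\in\Aut_\F(Q)$. Then $\alpha|_Q$ extends to some $\alpha'\in\Aut_\F(P)$ which agrees with $\alpha$ modulo $Z(Y)$. If $\alpha$ centralises $Z(Y)$, then $\alpha\in\Aut_\F(P)$.
\end{lem}

\begin{proof}
The extension axiom gives an extension $\alpha'$, which agrees with $\alpha$ modulo $C_S(Q)=Z(Q)$. By (F3), after replacing $\alpha'$ by a suitable power we may assume that $(\alpha')^{p+1}=1$. As $\alpha'$ is trivial on $P/Q$ and on $Q/Y$, it is trivial on $P/Y$. Thus it agrees with $\alpha$ modulo $Y\cap Z(Q)\le Z(Y)$. Now suppose that $\alpha$ centralises $Z(Y)$. For $x\in P^\alpha$ we have $\alpha'(x)=xz$ with $z\in Z(Y)$ and $z^{p+1}=1$, so $z=1$. Since $P=YP^\alpha$, we get $\alpha'=\alpha$.
\end{proof}

\section{Roots and essential subgroups}\label{sec:roots}

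Let $\omega$ be a primitive $p$-th root of unity, and set
\[
\sT=\QQ_p(\omega)/\ZZ_p[\omega],\qquad\sS=\sT\rtimes\gen\omega .
\]
The torus $\sT$ has rank $p-1$, and $\omega-1$ is surjective on it with kernel $Z(\sS)$ of order $p$. So for $x\in\sS\setminus\sT$ the coset $x\sT$ is a single $\sT$-conjugacy class, and $C_\sS(x)=\gen x\times Z(\sS)\cong(\ZZ/p)^2$.

\begin{defn}\label{root}
A \emph{root} of $\F$ is a pair $(K,C)$ of subgroups of $S$ which satisfies the following conditions.
\begin{enumerate}[(R1)]
\item $[K,C]=1$, $T\le KC$ and $K/(K\cap C)\cong\sS$.
\item If $V\le K$ is the preimage of $C_\sS(x)$ for some $x\notin\sT$, then $[V,V]=K\cap C$ and $VC$ is $\F$-centric.
\item Let $\Lambda(V,C)$ be the group of automorphisms of $VC$ which centralise $C$, normalise $V$, and have determinant one on $V/[V,V]\cong(\ZZ/p)^2$. Then some element of order $p+1$ in $\Lambda(V,C)$ lies in $\F$.
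\end{enumerate}
We call $V$ a \emph{core} of the root.
\end{defn}

All cores are conjugate under $K_0$, so the choice does not matter. A core is $(\ZZ/p)^2$, or $Q_8$, or extraspecial of order $p^3$ and exponent $p$. The group $N_K(V)$ induces a transvection on $V/[V,V]$, and a transvection and an element of order $p+1$ generate $\SL_2(p)$. Hence $\Lambda(V,C)$ is an extension of $\SL_2(p)$ by $\Inn(V)$, and all of it lies in $\F$.

Write $U=C_0$. Then $K\cap T=K_0=[T,V]$ and $T=K_0U$. The group $Z(K)\le K_0$ has order $p$, and $C_T(K)=UZ(K)$. It follows that
\begin{equation}\label{types}
T\cap C=U\ \text{ if $V$ is abelian},\qquad T\cap C=C_T(K)\ \text{ otherwise}.
\end{equation}
Any $\chi\in\Hom_\F(KC,S)$ carries $(K,C)$ to a root. Since $KC\le N_S(U)$, by (F1) every root can be moved in this way to one for which $U$ is fully normalised.

\begin{prop}\label{ess}
Let $E$, $G$, $H$ be as in Lemma \ref{ind}, and assume $T\not\le E$. Then there exist $\sigma\in G\setminus H$ of order $p+1$, an $\F$-centric subgroup $Q\trianglelefteq E$ with $N_S(Q)>E$, and roots $(K_i,C_i)$ with cores $V_i\le Q$, $1\le i\le k$, such that the following hold.
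\begin{enumerate}[\rm(a)]
\item The $V_i$ are $\sigma$-invariant and are permuted transitively by $E$. Also $V_j\le C_i$ for $j\ne i$, and $[E,\sigma]=V_1\cdots V_k$. This product is direct if the $V_i$ are abelian.
\item $Q\le N_E(V_i)=V_i(E\cap C_i)$, and $\sigma$ normalises $E\cap C_i$.
\item There are $\sigma_i\in\Lambda(V_i,C_i)$ with $\sigma_i|_{V_i}=\sigma|_{V_i}$, and $\sigma|_Q=\sigma_1|_Q\cdots\sigma_k|_Q$.
\item Suppose that $T/E_0$ has rank at most $p-1$, and set $D=T\cap C_1$. Then $k=1$ and $E=V_1C_1$. Every $p$-element of $G$ which normalises $D$ and $V_1D$, and is trivial on $V_1D/D$, is inner.
\end{enumerate}
\end{prop}

\begin{proof}
Set $A=N_T(E)$, $B=E\cap T$ and $\sA=\Aut_A(E)$. Then $A>B$ by (F4), and $c_a$ is not inner for $a\in A\setminus B$, since $E$ is centric. The group $\sA$ is trivial on $B$ and on $E/B$, and is normalised by $\Inn(E)$.

\step1{A conjugate opposite to $B$}
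For $g\in G\setminus H$ put $L_g=\gen{\sA,{}^g\sA}$. Choose $g$ so that the image of $L_g$ in $\Out_\F(E)$ has least order. A non-inner $h\in{}^g\sA$ lies outside $H$, and $L_h\le L_g$. By minimality $h=g'c_e$ with $g'\in L_h$ and $e\in E$, and then $L_{g'}=L_h$. So we may assume that $g$ belongs to $L=L_g$.

By Lemma \ref{ind}(b), $H/\Inn(E)$ contains the normaliser in $\Out_\F(E)$ of each of its nontrivial $p$-subgroups. It therefore contains each $p$-subgroup which it meets nontrivially. If $L$ normalises a $p$-subgroup $Y\le G$, it follows that $Y\sA\le H$. Since $L\not\le H$, we conclude:
\begin{equation}\label{star}
\text{every $p$-subgroup of $G$ normalised by $L$ lies in $\Inn(E)$.}
\end{equation}
In particular $L$ is not a $p$-group.

Set $X=g(B)$, $D=B\cap X$ and $V=BX$. These are normal in $E$, and $E_0\le D\le Z(V)$. The group $L$ is trivial on $D$ and on $E/V$, so $V\neq D$. Let bars denote images modulo $D$. Then $\bar V=\bar B\times\bar X$ is finite abelian, with $|\bar B|=|\bar X|$. The actions of $L$ and $E$ on $\bar V$ commute, because $L$ is trivial on $E/V$. We claim that
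\begin{equation}\label{opp}
C_{\bar X}(a)=1\quad\text{for all }a\in A\setminus B.
\end{equation}
Indeed $h=g^{-1}c_ag\notin H$, and ${}^gL_h\le\gen{c_a,{}^g\sA}\le L$. By minimality, $L\le\gen{c_a,{}^g\sA}\Inn(E)$. If the $E$-invariant group $C_{\bar X}(a)$ were nontrivial, it would contain an $E$-fixed $x\ne1$. Then $x$ would be fixed by $L$, so $x=g^{-1}(x)\in\bar B$, which is absurd.

Thus $[a,-]\colon\bar X\to\bar B$ is an isomorphism for each $a\in A\setminus B$. Taking $a$ with $a^p\in B$ shows that $\bar X$ and $\bar B$ are $\FF_p$-vector spaces. Let $k$ be their dimension.

\step2{The action on the torus}
By \eqref{opp}, $\bar X$ acts faithfully on $\bar T=T/D$. Also $C_{\bar T}(X)=\bar B$, since a nontrivial $E$-fixed element of $C_{\bar T}(X)/\bar B$ would contradict \eqref{opp}. So commutators embed $M=C_{T/B}(X)$ as an $E$-submodule of $\Hom(\bar X,\bar B)$. The nonzero elements of $M^E=A/B$ are isomorphisms. Choose nonzero $E$-fixed elements $x_0\in\bar X$ and $\beta\in\bar B^*$. The $E$-maps
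\begin{equation}\label{two}
M\to\bar B,\quad m\mapsto m(x_0),\qquad\qquad M\to\bar X^*,\quad m\mapsto\beta\circ m
\end{equation}
are injective on $M^E$. As $E$ is a $p$-group, they are injective.

Since $C_{\bar T}(X)$ is finite, $\bar T$ is generated by the subtori $C_{\bar T}(Y)_0$, where $Y$ is a hyperplane of $\bar X$. Let $\bar T_1,\dots,\bar T_l$ be the nontrivial ones, belonging to the hyperplanes $\ker\chi_i$. By faithfulness the $\chi_i$ span $\bar X^*$, and we may assume that $\chi_1,\dots,\chi_k$ is a basis. As a module over $\bar X/\ker\chi_i$, the torus $\bar T_i$ is a sum of copies of $\sT$. Hence $\chi_i\otimes(\bar T_i\cap\bar B)\subseteq M$. By the second map in \eqref{two}, $\bar T_i\cap\bar B$ is a line $\gen{b_i}$, so $\bar T_i\cong\sT$. By the same map, the elements $\chi_i\otimes b_i$ with $i\le k$ form a basis of $M$. By the first map, $b_1,\dots,b_k$ is a basis of $\bar B$.

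Let $x_1,\dots,x_k$ be the basis of $\bar X$ dual to the $\chi_i$. We have shown that $M$ is the space of diagonal matrices. Looking at its elements of rank one gives $l=k$. The map $\prod\bar T_i\to\bar T$ is injective on $\bar X$-fixed points, so it is an isomorphism. Thus
\[
\bar T\bar X=\prod_{i=1}^k\bar T_i\gen{x_i}\cong\sS^k .
\]
The group $E$ permutes the factors. Each orbit supports a nonzero element of $M^E$, so there is only one orbit. Hence $M\cong\bar B$ is a transitive permutation module for $E$, and $|A/B|=p$.

\step3{The action of $L$ on $\bar V$}
As $\bar B^E$ is a line, $\End_E(\bar B)$ is a local ring with residue field $\FF_p$. Let $\fm$ be its maximal ideal. Identify $\bar X$ with $\bar B$ by a nonzero element of $M^E$. Then the images of $\sA$ and ${}^g\sA$ in $\Aut(\bar V)$ are generated by
\[
\alpha=\begin{pmatrix}1&1\\0&1\end{pmatrix}\quad\text{and}\quad
\alpha'=\begin{pmatrix}1&0\\u&1\end{pmatrix},
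\]
where $u\in\End_E(\bar B)$ is a unit. We may take $u\equiv-1\bmod\fm$. Reduction modulo $\fm$ maps $L$ onto $\SL_2(p)$. Its kernel $O$ is a $p$-group by (F4), so $O\le\Inn(E)$ by \eqref{star}.

The image of $O$ in $\SL_2(\FF_p[u])$ therefore commutes with $\alpha$ and $\alpha'$. So it consists of scalars $r\equiv1$ with $r^2=1$, and is trivial if $p$ is odd. If $p=2$, then $\alpha$ and $\alpha'$ are conjugate in $\gen{\alpha,\alpha'}$, because $g\in L$. This group is then dihedral of twice odd order, and again the image of $O$ is trivial. In both cases the relation $\alpha\alpha'\alpha=\alpha'\alpha\alpha'$, which holds modulo $\fm$, holds exactly. This forces $u=-1$. So $L$ acts diagonally, through $\SL_2(p)$, on $\bar V=\bigoplus\bar V_i$, where $\bar V_i=\gen{b_i,x_i}$.

Let $Y\le G$ be the group of elements which normalise $D$ and $V$ and are trivial on each $\fm^j\bar V/\fm^{j+1}\bar V$. Then $L$ normalises $Y$. The group $[Y,L]\le Y$ is trivial on $D$ and on $E/V$, so it is a $p$-group, and it lies in $\Inn(E)$ by \eqref{star}. Thus $L$ normalises $\gen\eta\Inn(E)$ for every $\eta\in Y$. By \eqref{star} again,
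\begin{equation}\label{Y}
\text{every $p$-element of $Y$ is inner.}
\end{equation}

\step4{The subgroup $Q$}
Set $Q=C_E(\bar V)$. It acts trivially on $M$, so it is normalised by the preimage of $M$ in $T$. In particular $N_S(Q)\ge AE>E$.

Choose $\chi\in\Hom_\F(N_S(Q),S)$ with $\chi(Q)$ fully normalised. If $C_S(\chi(Q))\not\le\chi(E)$, then some element of $C_S(\chi(Q))\setminus\chi(E)$ normalises $\chi(E)$. It gives a non-inner $p$-element of $G$ which centralises $V$, contrary to \eqref{Y}. Therefore $C_S(\chi(Q))\le\chi(C_E(Q))\le\chi(Q)$, and $Q$ is centric.

Let $\sM$ be the $p$-group of those $\F$-automorphisms of $Q$ which are trivial on $B$ and on $Q/B$. Each of them defines an element of $\Hom(\bar X,\bar B)$. We claim that
\begin{equation}\label{diag}
\text{the image of $\sM$ in $\Hom(\bar X,\bar B)$ is $M$.}
\end{equation}
The image contains $M$, and the first map in \eqref{two} is onto. So it is enough to show that the stabiliser $\sM_0$ of $x_0$ in $\sM$ is trivial on $\bar V$. Since $E$ preserves $\bar X$, this holds if $\sM_0\le\Aut_E(Q)$.

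Suppose not. As $\Aut_E(Q)$ normalises $\sM_0$, some $\eta\in\sM_0\setminus\Aut_E(Q)$ normalises $\Aut_E(Q)$. It extends to an element $\hat\eta\in G$, which is a $p$-element by (F3). Commutators of $\eta$ with $\Aut_E(Q)$ lie in $\sM\cap\Aut_E(Q)$, so they are trivial on $\bar V$. Thus $\eta$ defines an element of $\End_E(\bar B)$. This element is singular, hence in $\fm$. So $\hat\eta\in Y$, which contradicts \eqref{Y}.

\step5{Conditions {\rm(R1)} and {\rm(R2)}}
Choose $\sigma\in L$ of order $p+1$. Then $L=\gen{\sA,\sigma}O$, so $\sigma\notin H$. By coprime action, $E=VE^\sigma$ and $V\cap E^\sigma=D$. Let $V_i$ be the commutator of $\sigma$ with the preimage of $\bar V_i$ in $V$. Then $V_i$ maps onto $\bar V_i$ with kernel $[V_i,V_i]$, and $[E,\sigma]=V_1\cdots V_k$.

The commutator pairing $\bar V\times\bar V\to D$ is invariant under the $i$-th basis element of $M$ and under its conjugate by $\sigma$. These generate $\SL(\bar V_i)$ and fix $\bar V_j$ for $j\neq i$. So $[V_i,V_j]=1$.

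Let $E_i=N_E(V_i)$, the stabiliser of the index $i$. It is trivial on $\bar V_i$. So $E_i\cap E^\sigma$ acts on $V_i$ by inner automorphisms which commute with $\sigma$, that is, trivially. Hence
\[
E_i=V_iR_i\quad\text{and}\quad[V_i,R_i]=1,\qquad\text{where }R_i=(E_i\cap E^\sigma)\prod_{j\ne i}V_j .
\]

Let $\tau=\sigma$ if $p=2$, and $\tau=\sigma^{(p+1)/2}$ otherwise. Replacing $\sigma$ by $\tau$ changes neither $E^\sigma$ nor the $V_i$, and $O\gen\tau\trianglelefteq L$. So each element of $A$ conjugates $\gen\tau$ to the same subgroup as some element of $V$ does. Since $V$ normalises $V_i$ and $R_i$, so does $A$.

Set $T_i=[T,V_i]$ and $T_i'=\prod_{j\neq i}T_j$. The torus $T_i$ has rank $p-1$ and maps onto $\bar T_i$, while $V_i$ centralises $T_i'$. Fix $a\in A\setminus B$. The $p$-group $E_i$ acts on $T_i$ through a group of order $p$, which is the image of $V_i$. Now $[R_i,a]\le R_i\cap V=D\prod_{j\ne i}V_j$. So $R_i$ fixes the $i$-th coordinate of $\bar a$, whereas $V_i$ does not. Hence $[R_i,T_i]=1$. Define
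\[
K_i=T_iV_i,\qquad C_i=R_iT_i'.
\]
These commute, $T=DT_iT_i'\le K_iC_i$, and $E\cap C_i=R_i$. Projecting to $\sS^k$ shows that $K_i\cap C_i=K_i\cap D$, with quotient $\sS$.

Let $x\in V_i\setminus T$. Then $b=[a,x]$ lies in $V_i\cap T_i$ but not in $D$, and $b$ and $[b,x]$ generate $V_i\cap T$. So $K_i\cap D=T_i\cap D$. This lies in $C_{T_i}(x)$, which has order $p$. If it is nontrivial, then $[b,x]\neq1$. In either case $K_i\cap C_i=[V_i,V_i]$. Finally $V_iC_i$ contains $Q$, so it is centric.

\step6{Condition {\rm(R3)}}
Let $\sigma_i\in\Lambda(V_i,C_i)$ agree with $\sigma$ on $V_i$. We show that $\sigma_1$ lies in $\F$; the other indices are alike. The group $N_{K_1}(V_1)$ normalises $E_1$ and centralises $R_1$. The automorphisms which it induces on $E_1$, together with their conjugates by $\sigma$, generate the restriction of $\Lambda(V_1,C_1)$ to $E_1$. So this restriction lies in $\F$.

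Let $U_n\le T_1'$ consist of the elements whose coordinate in $\bar T_j$ is killed by $(x_j-1)^n$ for every $j$. Set $P_n=QU_n$. Then $P_1=Q$ and $P_n\trianglelefteq P_{n+1}$. Assume that $\sigma_1|_{P_n}$ lies in $\F$. If $V_1$ is nonabelian, then so does $\sigma_1|_{P_{n+1}}$, by Lemma \ref{ext}. If $V_1$ is abelian, that lemma gives $\sigma'\in\Aut_\F(P_{n+1})$ of the form
\begin{equation}\label{lambda}
\sigma'(vc)=\sigma(v)\lambda(c)c\qquad(v\in V_1,\ c\in P_{n+1}\cap C_1),
\end{equation}
where $\lambda$ is a homomorphism into $V_1$ which is trivial on $P_n\cap C_1$. We show that $\lambda$ is trivial.

Let $t\in U_{n+2}$. The restriction of $\sigma'^{-1}c_t^{-1}\sigma'c_t$ to $Q$ has the form $q\mapsto q\mu(q)$, where $\mu\in\Hom(Q/BV_1,V_1)$ is given by
\[
\mu(c)=\sigma^{-1}\lambda(c^{-1}tct^{-1})\qquad(c\in Q\cap C_1).
\]
The set of all $\mu\in\Hom(Q/BV_1,V_1)$ for which $q\mapsto q\mu(q)$ lies in $\F$ is a group. It is stable under $\SL(V_1)$, hence under $\End(V_1)$. If such a $\mu$ were nontrivial on some $V_j$ with $j\ne1$, we could compose it with a linear map onto $V_1\cap B$ and obtain an element of $\sM$ whose matrix is not diagonal. This is excluded by \eqref{diag}. So $\lambda$ is trivial on $[V_j,U_{n+2}]$ for all $j\ne1$. These groups generate $U_{n+1}$ modulo $U_1$, so $\lambda$ is trivial.

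By induction and the continuity axiom for saturated fusion systems, $\sigma_1|_{QT_1'}$ lies in $\F$. Apply Lemma \ref{ext} once more, to $QT_1'\trianglelefteq E_1T_1'=V_1C_1$. We are done unless $V_1$ is abelian. In that case we obtain $\sigma'\in\Aut_\F(V_1C_1)$ of the form \eqref{lambda}, with $\lambda$ trivial on $T_1'$. By (F3), $\sigma'$ and $\sigma_1$ differ on $E_1$ by an inner automorphism. So $\sigma'$ normalises $R_1$, and $\lambda(R_1)\le R_1\cap V_1=1$. Hence $\sigma'=\sigma_1$.

Thus the $(K_i,C_i)$ are roots. Parts (a)--(c) follow from Step 5, as $Q=(Q\cap E^\sigma)V_1\cdots V_k$. Part (d) follows from \eqref{Y}, since $T/D$ has rank $k(p-1)$.
\end{proof}

\section{Fusion systems are determined by their roots}\label{sec:fus}

\begin{proof}[Proof of Theorem \ref{A}(i)]
Suppose that $\F\ne\F'$, and put $\F_1=\F\cap\F'$. Apply Lemma \ref{ind} to each of $\F$ and $\F'$ which differs from $\F_1$, and take a resulting subgroup $E$ of largest order. By symmetry we may assume that it comes from $\F$. The two systems then have the same morphisms on all subgroups of larger order, and $T\not\le E$. Use the notation of Proposition \ref{ess}.

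Choose $\chi\in\Hom_{\F'}(N_S(Q),S)$ with $\chi(Q)$ fully normalised in $\F'$. As $N_S(Q)>E$, the morphism $\chi$ lies in $\F$. So $\chi(Q)$ contains its centraliser, and $Q$ is $\F'$-centric. Each $\sigma_i$ lies in $\F'$ by hypothesis, and hence so does $\sigma|_Q$. We show that $\sigma$ lies in $\F'$, which contradicts $\sigma\notin H$.

Put $Y=[E,\sigma]$. If the $V_i$ are nonabelian, then $\sigma$ centralises $Z(Y)$, and Lemma \ref{ext} applies. Otherwise that lemma gives $\sigma'\in\Aut_{\F'}(E)$ which agrees with $\sigma$ on $Q$ and modulo $Y$. Write $N_E(V_1)=V_1\times R$, where $R=E\cap C_1$. On this group $\sigma'\sigma_1\sigma'^{-1}$ and $\sigma_1$ differ by an inner automorphism, by (F3) for $\F'$. So the former normalises $R$. Being trivial modulo $V_1$, it centralises $R$. Its fixed subgroup is $\sigma'(R)$, so $\sigma'(R)=R$.

Now $\sigma^{-1}\sigma'$ is given by a cocycle $E/Y\to Y$. On $N_E(V_1)/Y$ this cocycle takes values in $R\cap Y=V_2\cdots V_k$. The module $Y$ is induced from $V_1$, so the cocycle is a coboundary by Shapiro's lemma. Hence $\sigma^{-1}\sigma'$ is inner, and $\sigma$ lies in $\F'$.
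\end{proof}

To apply the theorem we need to know that a root is essentially determined by the subtorus $C_0$.

\begin{prop}\label{max}
Let $U$ be a fully normalised subtorus which equals $C_0$ for some root $(K,C)$. Then there is a root $(K^*,C^*)$ with $C^*_0=U$ and $K^*C^*=N_S(U)$ such that:
\begin{enumerate}[\rm(a)]
\item every root $(K,C)$ with $C_0=U$ has $K=K^*$ and $C\le C^*$;
\item every $\F$-automorphism of $TK^*$ normalises $K^*$;
\item if $V^*$ is a core, then every element of $\Lambda(V^*,C^*)$ which normalises $V^*\cap T$ extends to an $\F$-automorphism of $K^*C^*$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\E=N_\F(U)$, a saturated fusion system over $S_U=N_S(U)$. Roots of $\F$ with $C_0=U$ are roots of $\E$. In this proof we consider only roots of $\E$ with $C_0=U$. Since one exists, $N_\E(T)\ne\E$. Let $E$ be given by Lemma \ref{ind} for this pair. Then $T\not\le E$. Also $U\le E$, because $\E$-automorphisms of $E$ extend to $EU$. Proposition \ref{ess}(d) gives a root $(K^*,C^*)$ with core $V^*$ and $E=V^*C^*$. Put $D=T\cap C^*$.

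Let $\Omega$ be the set of elements of $C_S(U)$ which are $\E$-conjugate into $T$. For any root we have
\[
\Omega\cap KC=TK .
\]
To see this, note that by means of $K_0$ and $\Lambda(V,C)$ an element $kc\in KC$ is conjugate to $k'c$ with $k'\in K_0$. If $c\in T$, then $kc\in\Omega$. Conversely, if $kc\in\Omega$, then $k'c$ centralises $K_0U=T$, and $c\in T$ by (F6).

It follows that the normaliser of $R=K^*C^*$ in $S_U$ normalises $TK^*$, and by \eqref{types} it normalises $D$. Since $TK^*/D\cong\sS$, each element of this normaliser can be multiplied by an element of $T$ so that it normalises $V^*D$ and is trivial on $V^*D/D$. It then normalises $E=C_R(V^*D/D)$, and it lies in $E$ by Proposition \ref{ess}(d). So $R$ is its own normaliser. Therefore $R=S_U$, and $\Omega=TK^*=TK$ for every root.

Next, if a root $(K,C)$ has an abelian core $V$, then
\begin{equation}\label{nontoral}
\text{$VU$ is not $\E$-conjugate into $T$.}
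\end{equation}
Otherwise (F1) and (F6) give $\chi\in\Hom_\E(VC,S_U)$ with $\chi(VU)\le T$. Then $\chi(VC)$ fixes $p^2$ elements of $T/U$, so it lies in $TC^*$ and centralises $K_0^*$. This is impossible, as $VC$ is centric.

For an abelian core we have $VU=\gen xC_T(\Omega)$ for some $x\in\Omega$. On the other hand, by \eqref{types}, a root with nonabelian core conjugates every such subgroup into $T$. So the two types do not both occur, and $T\cap C=D$ for every root.

Let $V^*D\le P\le E$. Call $\sigma\in\Aut_\E(P)$ \emph{good} if it has order $p+1$, is trivial on $D$ and on $P/V^*D$, and has determinant one on $V^*D/D$. We claim that all good automorphisms have the same subgroups $[P,\sigma]$ and $P^\sigma$. These must then be $V^*$ and $P\cap C^*$.

Any $\chi\in\Hom_\E(P,S_U)$ maps $V^*D=P\cap\Omega$ into $\Omega$ but not into $T$; for abelian $V^*$ this is \eqref{nontoral}. If $V^*$ is nonabelian, then $\chi([V^*,V^*])$ lies in $K_0^*$ and is centralised by $\chi(V^*)$, so it equals $Z(K^*)$. In both cases $\chi(D)=D$, and $\chi(V^*D)$ is $T$-conjugate to $V^*D$. So in proving the claim we may assume that $P$ is fully normalised in $\E$. The elements of $\Aut_\E(P)$ which are trivial on $D$, $V^*D/D$ and $P/V^*D$ form a normal $p$-subgroup $O$. Hence $O\le\Aut_{S_U}(P)$, and so $O\le\Aut_E(P)$. In particular $O$ normalises $V^*$ and $P\cap C^*$. By the Schur--Zassenhaus theorem, every good automorphism is $O$-conjugate to the restriction of an element of $\Lambda(V^*,C^*)$. This proves the claim.

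Given a root $(K,C)$, choose its core $V$ with $VD=V^*D$. Then $P=VC\le E$, and the claim gives $V=V^*$ and $C\le C^*$. Also $K=[T,V]V=K^*$. This proves (a). It also shows that $V^*C^*$ is $\F$-centric, so that $(K^*,C^*)$ is a root of $\F$.

An $\F$-automorphism of $TK^*$ normalises $U=Z(TK^*)_0$. After composition with a conjugation by $T$ it normalises $V^*D$, and then it normalises $V^*$ by the claim. This proves (b).

An automorphism as in (c) normalises the group induced on $E$ by $N_{K^*}(V^*)$, so it extends to a subgroup larger than $E$. By Lemma \ref{ind}(a) it lies in $N_\E(T)$, and so it extends to $TE=K^*C^*$.
\end{proof}

\begin{lem}\label{theta}
Let $p$ be odd and let $(K,C)$ be a root with core $V$. There is $\theta\in\Aut_\F(KC)$ of order $p-1$ which centralises $C$, normalises $K$ and $V$, and is such that $\gen\theta$ acts faithfully on both $V/(V\cap T)$ and $(V\cap T)/[V,V]$.
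\end{lem}

\begin{proof}
We may assume that $C_0$ is fully normalised. Lift a generator of the diagonal torus of $\SL_2(p)$ to an element of order $p-1$ in $\Lambda(V,C^*)$, and extend it by Proposition \ref{max}(c). By (F3), a suitable power of the extension is an extension of order $p-1$. It normalises $K=[T,V]V$, and we restrict it to $KC$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{B}]
One implication is clear. Let $\psi$ be a normal Adams automorphism which preserves $N_\F(T)$. Let $(K,C)$ be a root, put $R=KC$, and take $\theta$ as in Lemma \ref{theta}. Then $K=[R,\theta]$ and $C=C_R(K)\cap R^\theta$.

We have $\psi(R)=R$, and $\psi\theta\psi^{-1}\in\Aut_\F(R)$ agrees with $\theta$ on $T$ and on $R/T$. The $\F$-automorphisms of $R$ which are trivial on $T$ and on $R/T$ form a normal $p$-subgroup. By the Schur--Zassenhaus theorem, this subgroup contains an element $\chi$ such that $\chi\psi|_R$ commutes with $\theta$. So $\chi\psi$ normalises $K$ and $C$, and $(\psi(K),\psi(C))=(\chi^{-1}(K),\chi^{-1}(C))$ is a root. The same applies to $\psi^{-1}$. Now use Theorem \ref{A}(i).
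\end{proof}

\section{Self equivalences}\label{sec:self}

Suppose for the moment that $p=2$. For a root $(K,C)$, the group $\Aut_K(T)$ is generated by a reflection $s$. Let $\Sigma$ be the set of $W$-conjugates of these reflections, so that $W_0=\gen\Sigma$. Write $T_s=[T,s]$ and $U_s=C_T(s)_0$. As $W$ is finite, $U_s$ determines $s$. By Proposition \ref{max}, whether a root has abelian core depends only on the $W$-class of its reflection. Let $\Sigma'\subseteq\Sigma$ be the union of the classes for which it does.

For $s\in\Sigma'$ we have $T=T_s\times U_s$, so $s\equiv1\bmod2$ in $\Aut(T)\cong\mathrm{GL}_r(\ZZ_2)$. A finite group of such matrices is elementary abelian. So the elements of $\Sigma'$ commute, and there is a $W$-invariant decomposition
\begin{equation}\label{split}
T=T'\times T'',\qquad T'=\prod_{s\in\Sigma'}T_s,\qquad T''=\bigcap_{s\in\Sigma'}U_s,
\end{equation}
in which the product defining $T'$ is direct. By \eqref{types}, $Z=(T'')^{W_0}$.

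\begin{proof}[Proof of Theorem \ref{A}(ii)]
Let $\Psi$ be an isotypical automorphism of $\L$ which is the identity on $\N$. We must show that it is a conjugation. For odd $p$ this follows from (F5), so let $p=2$. Note that $\Psi$ fixes all objects and all morphisms given by elements of $S$, and that it commutes with restriction. So if it fixes one lift of an $\F$-morphism, then it fixes every lift.

For a root $(K,C)$ with core $V$, let $\tilde\Lambda\le\Aut_\L(VC)$ be the preimage of $\Lambda(V,C)\Inn(VC)$. It is an extension of $\SL_2(2)$ by $VC$. The restriction of $\Psi$ to $\tilde\Lambda$ is given by a cocycle $\SL_2(2)\to Z(VC)$ which vanishes on a Sylow $2$-subgroup. So it is conjugation by an element of $Z(VC)$ which centralises $N_K(V)$, that is, by an element of $Z(K)Z(C)$. The group $Z(C)$ is central in $\tilde\Lambda$. Hence $\Psi$ is trivial on $\tilde\Lambda$ if $V$ is nonabelian. If $V$ is abelian, $\Psi$ acts as conjugation by a unique element of $Z(K)\cong\ZZ/2$.

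Whether this element is trivial is unaffected by enlarging $C$. It is also unaffected by moving the root, or its core, along a morphism of $\N$. By Proposition \ref{max}, it depends only on the $W$-class of the reflection $s$. We thus obtain a $W$-equivariant family of elements $y_s\in T_s$, $s\in\Sigma'$. Their product $y$ is fixed by $W$, so conjugation by $y$ is the identity on $\N$. For a root with reflection $s$, we have $y\in y_sZ(C)$ if $s\in\Sigma'$, and $y\in Z(C)$ otherwise, by \eqref{split} and \eqref{types}. After composing $\Psi$ with conjugation by $y$, we may therefore assume that it is trivial on every $\tilde\Lambda$.

Let $\F_1$ be the fusion system generated by the images of the morphisms fixed by $\Psi$. Suppose that $\F_1\ne\F$, and take $E$ as in Lemma \ref{ind}. It is not an object of $\N$, so Proposition \ref{ess} applies. By part (c) of that proposition, $\Psi$ fixes the lifts of $\sigma|_Q$. Hence it fixes the lifts of $\sigma$, contrary to $\sigma\notin H$. So $\F_1=\F$, and $\Psi$ is the identity.
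\end{proof}

Now let $p$ be arbitrary and let $\G$ be weakly connected. Then $\N$ is the transporter category of $N$ on the subgroups between $T$ and $S$, and $N_\F(T)=\F_S(N)$. An automorphism of $N$ which is the identity on $S$ is given by a cocycle $W\to T$ vanishing on a Sylow $p$-subgroup. So
\begin{equation}\label{rigidN}
\text{an automorphism of $N$ trivial on $S$ is $c_t$ for some $t\in Z(S)\le T$.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{A}(iii)]
By \eqref{rigidN} and part (ii), the map $\Out_\typ(\L)\to\Out_\fus(S)$ is injective, so $\varprojlim^1\Z=0$. Part (ii) also shows that $\Out_\typ(\L)$ embeds in $\Out(N)$, since $N_N(S)=\Aut_\L(S)$. Suppose that $\phi\in\Aut(N)$ normalises $S$ and permutes the roots. By part (i) and (F5), $\phi|_S$ is covered by an automorphism $\Psi$ of $\L$. By \eqref{rigidN}, $\Psi|_N$ and $\phi$ differ by conjugation by an element of $T$.
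\end{proof}

\section{The group of unstable Adams operations}\label{sec:ad}

In this section $\G$ is weakly connected. An automorphism of $N$ which is the $\zeta$-power map on $T$ is the identity on $W$. So these automorphisms are the maps
\[
\phi_f(n)=f(n)n,\qquad f\in Z^1(N,T),\quad f|_T=\zeta-1 .
\]
Composing with conjugations by $T$ changes $f$ by coboundaries. Let $\mathcal A$ be the group of those $\phi_f$ which permute the roots. The proof of Theorem \ref{A}(iii) shows that restriction is an isomorphism
\begin{equation}\label{AdN}
\Ad(\G)/\Inn_T(\G)\cong\mathcal A/\Aut_T(N).
\end{equation}

\begin{proof}[Proof of Theorem \ref{C}(i)]
By Proposition \ref{B}, every $\phi_f$ lies in $\mathcal A$. Consider the exact sequence
\[
0\to H^1(W,T)\to H^1(N,T)\to\End_W(T)\to H^2(W,T).
\]
Up to sign, its last map sends $\zeta-1$ to $(\zeta-1)[N]$. The class $[N]$ has the same order as its restriction $[S]$ to a Sylow $p$-subgroup. The result follows from \eqref{AdN}.
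\end{proof}

For the prime $2$, and again in the next section, we need a familiar argument about braid relations which goes back to Tits \cite{Ti}. Write $\Phi_m$ for the $m$-th cyclotomic polynomial.

\begin{lem}\label{braid}
Let $p$ be any prime and $W'\le W$. Suppose that for each reflection $s\in W'$ of order $2$ we are given $K_s\le N$, mapping onto $\gen s$ with kernel $T_s=[T,s]$. Suppose that ${}^nK_s=K_{nsn^{-1}}$ for all $n$ over $W'$. Let $n_s\in K_s\setminus T$ and $n_t\in K_t\setminus T$, where $st$ has order $m>1$. Then
\[
d=(n_sn_tn_s\cdots)(n_tn_sn_t\cdots)^{-1}\qquad\text{($m$ factors in each bracket)}
\]
lies in $T_s\cap T_t$, and this group is annihilated by $\Phi_m(1)$.
\end{lem}

\begin{proof}
The element $d\in T$ is the product of $n_s$ with a conjugate of $n_s^{-1}$ or $n_t^{-1}$. This conjugate lies over $s$, so $d\in K_s\cap T=T_s$. By symmetry $d\in T_t$. Finally, $\Phi_m(st)$ annihilates $T_sT_t$, and $st$ fixes $T_s\cap T_t$ pointwise.
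\end{proof}

For the rest of this section $p=2$. By Proposition \ref{max}(a),(b) there is a unique $N$-equivariant family $\{K_s\}_{s\in\Sigma}$ of subgroups of $N$ such that every root with reflection $s$ has $K=K_s$.

\begin{lem}\label{AB}
The automorphism $\phi_f$ permutes the roots if and only if
\begin{enumerate}[\rm(A)]
\item $f(K_s)\subseteq T_s$ for all $s\in\Sigma$, and
\item $f(C_N(K_s))\subseteq U_s$ for all $s\in\Sigma'$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that (A) and (B) hold, and let $(K,C)$ be a root. Then $\phi_f$ normalises $K$ and $KC$. It normalises $C$ by (B) if the core is abelian, and because $C=C_{KC}(K)$ otherwise.

Conversely, suppose that $\phi_f$ permutes the roots. Coboundaries satisfy both conditions, so it is enough to check them for one $s$ in each class. We take $U_s$ fully normalised. Then $\phi_f$ normalises $K^*$ and $C^*$, which gives (A). If $s\in\Sigma'$, then $f$ induces a homomorphism $C_N(K_s)\to T/U_s$. It is trivial on $C^*$, and on $Z(K^*)$ since $\zeta-1$ is even. As $C^*Z(K^*)$ is a Sylow $2$-subgroup of $C_N(K_s)$, we get (B).
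\end{proof}

Let $N^0\le N$ be the preimage of $W_0$. For root data, the next lemma corresponds to the canonical splitting in \cite{AG1}.

\begin{lem}\label{N0}
For each $c\in2\ZZ_2$ there is exactly one class in $H^1(N^0,T)$ which restricts to $c$ on $T$ and satisfies {\rm(A)}. It satisfies {\rm(B)} with $N^0$ in place of $N$.
\end{lem}

\begin{proof}
By \cite{CE}, $W_0$ is a product of Weyl groups and copies of the Shephard--Todd group $G_{24}$. The latter is generated by three reflections, with defining relations
\[
r_i^2=(r_1r_2)^4=(r_2r_3)^4=(r_3r_1)^3=(r_1r_2r_1r_3)^3=1;
\]
see \cite{ST} or \cite[Section 1]{MM}. Hence $W_0$ is generated by reflections $s_1,\dots,s_l$, where $l$ is the rank of $[T,W_0]$, with defining relators $s_i^2$ and powers of products of two conjugates of generators. In a finite reflection group, every reflection of order $2$ is conjugate to a member of any generating set of such reflections. So $\Sigma$ is the set of all reflections of $W_0$, and each is conjugate to some $s_i$.

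Choose $n_i\in K_{s_i}\setminus T$, and let $\hat W=\gen{n_1,\dots,n_l}$. Let $T[2]$ be the group of elements of order at most $2$ in $T$. Then $n_i^2\in T[2]$. Since $\Phi_m(1)$ is $1$ or a prime, Lemma \ref{braid} shows that the $n_i$ satisfy all the defining relations modulo $T[2]$. So $\hat W\cap T\le T[2]$, and the formula
\[
f(tn)=t^c\qquad(t\in T,\ n\in\hat W)
\]
defines a cocycle. It satisfies (A), since every $K_s\setminus T$ meets $\hat W$.

The difference of two such cocycles is a cocycle $f$ on $W_0$ with $f(s_i)\in T_{s_i}$. The map $T\to\prod_iT_{s_i}$ with components $s_i-1$ has kernel $T^{W_0}$, so it is onto by comparison of ranks. Hence $f$ is a coboundary.

Let $s\in\Sigma'$. By Steinberg's theorem \cite{St}, the pointwise stabiliser of $T_s$ in $W_0$ is generated by reflections $t$. Each of them commutes with $s$ and has $T_t\le U_s$, so $[K_s,K_t]\le T_s\cap T_t=1$. Thus $C_{N^0}(K_s)$ is generated by these $K_t$ and by $C_T(s)=U_sZ(K_s)$. This gives (B).
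\end{proof}

Let $\xi$ be the class given by Lemma \ref{N0} for $c=2$, and write $\xi=(\xi',\xi'')$ according to \eqref{split}. By uniqueness it is invariant under $\pi$. There is an exact sequence
\[
0\to H^1(\pi,Z)\to H^1(N,T'')\to H^1(N^0,T'')^\pi\xrightarrow{\ d_2\ }H^2(\pi,Z),
\]
and we set
\begin{equation}\label{kappa}
\kappa=d_2(\xi'').
\end{equation}

\begin{proof}[Proof of Theorem \ref{C}(ii)]
Fix $\zeta\in\ZZ_2^\times$ and put $c=\zeta-1$. By \eqref{AdN} and Lemmas \ref{AB} and \ref{N0}, the elements of degree $\zeta$ correspond to the classes in $H^1(N,T')\times H^1(N,T'')$ which restrict to $\frac c2\xi$ on $N^0$ and satisfy (B). Condition (B) involves only the first component.

By Shapiro's lemma, $H^1(N,T')\cong\prod H^1(N_s,T_s)$, where $s$ runs over representatives of the classes in $\Sigma'$ and $N_s$ is the stabiliser of $s$. An automorphism of $K_s\cong\sS$ which is $\pm1$ on $T_s$ is inner, so $N_s=K_sC_N(K_s)$. Condition (B) says that the $s$-component is inflated from $K_s/Z(K_s)$. This extension of $\gen s$ splits and $H^1(\gen s,T_s)=0$, so
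\[
H^1(K_s/Z(K_s),T_s)\cong\Hom(T_s/Z(K_s),T_s).
\]
As $c$ is even, exactly one class in $H^1(N,T')$ satisfies (B) and has the required restriction to $T$. The same argument applies to $N^0$, so this class restricts to $\frac c2\xi'$.

It remains to extend $\frac c2\xi''$ to $N$. This is possible if and only if $\frac c2\kappa=0$, that is, if and only if $\zeta\in\Gamma_{n+1}(2)$. For $\zeta=1$ the extensions form the group $H^1(\pi,Z)$, and composition of automorphisms corresponds to addition of cocycles.
\end{proof}

\section{Connected $p$-local compact groups}\label{sec:conn}

Throughout this section $\G$ is connected. By (F6) it is weakly connected. Write $\bar S=S/T$, a Sylow $p$-subgroup of $W$.

\begin{lem}\label{closed}
If $\bar R\le\bar S$ is strongly closed in $\bar S$ with respect to $W$ and contains $\Aut_K(T)$ for every root $(K,C)$, then $\bar R=\bar S$.
\end{lem}

\begin{proof}
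Let $R$ be the preimage of $\bar R$ in $S$. The morphisms $\varphi$ for which $\varphi(x)\in R$ holds exactly when $x\in R$ form a subsystem $\F_1\supseteq N_\F(T)$. If $\F_1\ne\F$, then Proposition \ref{ess} gives $\sigma\notin\F_1$ with $[E,\sigma]\le R$, which is absurd. So $R$ is strongly closed in $\F$. As it contains $T$, it equals $S$.
\end{proof}

For $p=2$ this is all that we need. Assume until the proof of Theorem \ref{D} that $p$ is odd. Let $\ft=\Hom(\ZZ/p^\infty,T)\otimes\QQ$, a faithful $\QQ_pW$-module.

A \emph{root element} is a $W$-conjugate $s$ of a generator of some $\Aut_K(T)$. It has order $p$, and its \emph{support} $\ft_s=[\ft,s]$ is an irreducible $\QQ_p\gen s$-module of dimension $p-1$. By Lemma \ref{theta}, $s$ lies in a subgroup $F_s\cong\FF_p\rtimes\FF_p^\times$ of $W$ which is trivial on $\ft^s$. It acts on $\ft_s$ by its only faithful irreducible representation, the reduced permutation representation on $p$ points.

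Call two subgroups of $W$ \emph{orthogonal} if each is trivial on the support of the other. Commuting root elements generate equal or orthogonal subgroups. Moreover, all root elements in a $p$-subgroup $P\le W$ commute. To see this, let $J$ be generated by a maximal commuting set of them. A root element which normalises $J$ cannot permute the factors of $J$ nontrivially, since its support has dimension less than $(p-1)^2$. So it lies in $J$. Hence the normaliser of $N_P(J)$ in $P$ normalises $J$, and $N_P(J)=P$.

Consider the subgroup of $W$ generated by all its pseudo-reflections. Let $W_1\trianglelefteq W$ be the product of those of its irreducible components which contain a root element. Call a root element \emph{exotic} if it is not in $W_1$. If $p=3$ there are none, since $F_s$ is then an irreducible reflection group. We shall use two facts from the Shephard--Todd list \cite{ST}. In an irreducible reflection group, no degree of a basic invariant occurs more than twice. An irreducible group generated by pseudo-reflections of prime order $p\ge5$ has rank at most $2$.

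\begin{lem}\label{orth}
If $s$ is exotic, then $F_s$ is orthogonal to $W_1$.
\end{lem}

\begin{proof}
The components of $W_1$ have rank at least $2$, and $\dim\ft_s=p-1$. So $s$ normalises each component $W_c$. Suppose that it is nontrivial on $[\ft,W_c]$. Then $\ft_s\subseteq[\ft,W_c]$. Consider the ring of $W_c$-invariant polynomials on $[\ft,W_c]$. Its indecomposables have dimension at most $2<p-1$ in each degree, so $s$ acts trivially on them, and hence on the ring. By Galois theory $s\in W_c$, a contradiction. So $s$ is trivial on $[\ft,W_1]$, and $\ft_s\subseteq\ft^{W_1}$.
\end{proof}

\begin{lem}\label{grid}
The subgroup $J$ generated by the exotic root elements of $\bar S$ is strongly closed in $\bar S$ with respect to $W$.
\end{lem}

\begin{proof}
We may assume that $p\ge5$. Every conjugate $J'$ of $J$ is generated by the exotic root elements of any $p$-subgroup containing it, and so is normal there. Let $y\in\bar S\cap J'$. If $y$ centralises $J$, then $J$ and $J'$ are conjugate in $C_W(y)$ by Sylow's theorem, so $y\in J$.

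Suppose instead that $y$ does not centralise $J$. Then there are pairwise orthogonal exotic root elements $s_i=y^is_0y^{-i}$, $i\in\ZZ/p$. Their product $z$ commutes with $y$. We first show:
\begin{equation}\label{unique}
\text{a root element $r\in C_W(z)$ with $\ft_r\subseteq[\ft,z]$ is a power of some $s_i$.}
\end{equation}
Through $z$, the space $[\ft,z]$ is a $p$-dimensional vector space over $\QQ_p(\omega)$. The elements $r$ act on it as pseudo-reflections of order $p$. The irreducible components of the group which they generate have rank at most $2$. Each contains some $s_i$, so $y$ permutes them transitively. Hence there are $p$ components of rank one, which proves \eqref{unique}.

After conjugating $J'$ in $C_W(y)$, we may assume that $z$ normalises it. Write $y$ as a product of pairwise orthogonal root elements of $J'$. These factors are permuted by $z$. A factor fixed by $z$ commutes with $y$, so it is not a power of any $s_i$. By \eqref{unique} it is orthogonal to $z$, and we delete it from $y$; this does not alter the action of $y$ on the $s_i$. The space $\mathfrak w=[\ft,y]\cap[\ft,z]$ has dimension $(p-1)^2$, so exactly one $z$-orbit of factors remains. Thus $y=\prod_jr_j$ with $r_j=z^jr_0z^{-j}$, and \eqref{unique} also holds with the roles of $y$ and $z$ exchanged.

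Let $F$ be the diagonal copy of $F_{s_0}$ in $\prod_iy^iF_{s_0}y^{-i}$. It contains $z$ and commutes with $y$, so it permutes the $r_j$ transitively. Let $\theta$ generate the stabiliser of $r_0$, and let $\theta_0$ be its component in $F_{s_0}$. Write $\epsilon_y$ and $\epsilon_z$ for the averaging idempotents of $\gen y$ and $\gen z$.

The map $\epsilon_z$ embeds $\ft_{r_0}$ in $\ft^z=\ft^F$, so $\theta$ is trivial on $\ft_{r_0}$. Hence $1-\epsilon_z$ embeds $\ft_{r_0}$ in $\mathfrak w^\theta$. This embedding is onto, as both spaces have dimension $p-1$. Choose a nonzero $\theta$-fixed $v\in\ft_{s_0}$, and then $v'\in\ft_{r_0}$ with $(1-\epsilon_z)v'=(1-\epsilon_y)v$. Put
\[
e=v+\epsilon_zv'=v'+\epsilon_yv,\qquad e_{ij}=y^iz^je .
\]
The $p^2$ vectors $e_{ij}$ are distinct, and $e_{ij}$ lies in both $\ft_{s_i}+\ft^z$ and $\ft_{r_j}+\ft^y$. So $s_i$ cycles the $i$-th row of this array and fixes the other entries, and $r_j$ does the same with the $j$-th column. Also $\theta_0$ acts as a $(p-1)$-cycle in the row $i=0$ and fixes the other rows.

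The $e_{ij}$ span $[\ft,y]+[\ft,z]$, and all these elements of $W$ are trivial on the complement $\ft^{\gen{y,z}}$. The row and column cycles generate the alternating group on the array, and $\theta_0$ is odd. We have found an irreducible reflection subgroup $\Sym(p^2)$ of $W$ which contains $s_0$. This contradicts the assumption that $s_0$ is exotic.
\end{proof}

\begin{prop}\label{odd}
If $p$ is odd and $\G$ is connected, then $H^1(W,T)=0$ and $S$ splits over $T$.
\end{prop}

\begin{proof}
Since $J$ is abelian and strongly closed, $N_W(J)$ controls fusion in $\bar S$ \cite[Corollary I.4.7]{AKO}. It follows that $J(W_1\cap\bar S)$ is strongly closed, so it equals $\bar S$ by Lemma \ref{closed}. By Lemma \ref{orth}, $\bar S$ lies in a product $W'=\prod_cW_c$ of pairwise orthogonal groups. Here each $W_c$ is either a component of $W_1$ or a group $F_s$. Each is generated by $p'$-elements. Put $T_c=[T,W_c]$.

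We have $H^1(W_c,T_c)=0$. For $F_s$ this holds because $s-1$ is onto on $T_c$. For a pseudo-reflection group at an odd prime it is a theorem of Andersen \cite[Theorem 3.3]{An}. If $T_c\le M\le T$, then $W_c$ is trivial on $M/T_c$, so $H^1(W_c,M)=0$ too. Moreover, $T^{W_c}$ contains all the other tori $T_{c'}$. Applying the inflation--restriction sequence to one factor at a time gives $H^1(W',T)=0$. Since $W'$ has index prime to $p$, we get $H^1(W,T)=0$.

Next we show that the preimage $N_c$ of $W_c$ in $N$ splits over $T$. It is enough to check this over a subgroup of index prime to $p$. If $p^2\nmid|W_c|$, it holds because cores have exponent $p$, so that root elements lift to elements of order $p$. Otherwise, by \cite{CE}, $W_c$ is a Weyl group or a group $G(m,r,n)$ with $m\mid p-1$. It then has a reflection subgroup of index prime to $p$ which is an irreducible Weyl group of rank at least $3$.

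Apply Lemma \ref{braid} to this Weyl group, with $K_s$ generated by the involutions over $s$. Involutions lifting the simple reflections satisfy the Coxeter relations provided that $T_s\cap T_t=1$ for distinct simple $s,t$. The lemma gives this unless $st$ has order $3$. In that case, after exchanging $s$ and $t$ if necessary, some third simple reflection $u$ commutes with $s$, while $tu$ has order $3$ or $4$. Then $tu$ inverts $T_s\cap T_t\le T_tT_u$. So this $p$-group is killed by $\Phi_3(-1)=1$ or by $\Phi_4(-1)=2$, and is trivial.

Let $\tilde W_c$ be a complement to $T$ in $N_c$. The group $T_c\tilde W_c$ is generated by the $p'$-elements of $N_c$, so it is normal in the preimage of $W'$. For $c\ne c'$ we get $[\tilde W_c,\tilde W_{c'}]\le T_c\cap T_{c'}$, and both complements centralise this intersection. The commutator map is therefore bimultiplicative. It is trivial, since $\tilde W_c$ is generated by $p'$-elements. So $\prod_c\tilde W_c$ is a complement to $T$ over $W'\ge\bar S$.
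\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
For odd $p$, the first isomorphism follows from Proposition \ref{odd} and Theorem \ref{C}(i). For $p=2$, Lemma \ref{closed} applied to $W_0\cap\bar S$ shows that $\pi$ has odd order, and we use Theorem \ref{C}(ii). The second isomorphism follows from the exact sequence of \cite[Theorem 1.2]{LL2} quoted in the introduction.

By \cite{BLO3}, restriction identifies $H^*(B\G;\ZZ_p)\otimes\QQ$ with the ring of $W$-invariant polynomials on $\ft$. Suppose that an automorphism $\Psi$ of $\L$, covering $\psi\in\Aut(S)$, acts trivially on this ring. Then $\psi|_T\in W$ by Galois theory. As $\psi|_T$ normalises $\bar S$, it is induced by an element of $N_N(S)=\Aut_\L(S)$. After composing $\Psi$ with a conjugation, we may assume that $\psi|_T$ is the identity. Then $\Psi$ is an unstable Adams operation of degree $1$, so it lies in $\Inn_T(\G)$ and is trivial in $\Out(B\G)$.
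\end{proof}

\end{document}
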